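\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\de}{\partial}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
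\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Topological universality of noncollapsed spaces]{Topological universality of noncollapsed spaces\\ with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in a stable range of dimensions, lower bounds on the Ricci curvature and on the volume impose no restriction on the topology of a simply connected manifold.

Every simply connected countable complex of dimension $m\ge2$ is homotopy equivalent to a complete $(2m+6)$-manifold with positive Ricci curvature and Euclidean volume growth. For every closed simply connected $m$-manifold $M$ and every $n\ge 3m+3$, the product $M\times S^{n-m}$ has a metric with $\Ric\ge n-1$ whose volume is bounded below by a positive constant depending only on $n$. In both cases a single limit space, which is a topological manifold, serves for all the examples of given dimensions.

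The proof has two main components:
\begin{itemize}
\item[(i)] A local procedure that deletes handles of index at least three from a weighted manifold, preserving positive Ricci curvature and convexity of the boundary.
\item[(ii)] A presentation of arbitrary simply connected homotopy types by cubical complexes with finitely many local patterns, which makes the volume bound uniform.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^n,g,p)$ be a complete pointed Riemannian manifold such that
\begin{equation}\label{eq:class}
\Ric_g\ge-(n-1)\,,\qquad \vol_g(B_1(p))\ge v>0\,.
\end{equation}
The Gromov--Hausdorff limits of such manifolds are the \emph{noncollapsed Ricci limit spaces} of Cheeger and Colding \cite{CC1}. One of the purposes of their theory is to find out how much topological information the two inequalities in \eqref{eq:class} carry.

Three kinds of positive results are known. First, the fundamental group is controlled: closed manifolds satisfying \eqref{eq:class} and a diameter bound have finitely many fundamental groups \cite{AndersonShort}, and a complete manifold with $\Ric\ge0$ and Euclidean volume growth has finite fundamental group \cite{AndersonTop,Li}. Second, the topology is trivial when the volume is almost maximal \cite{Perelman94,CC1}. Third, much more holds in low dimensions. Zhu proved a finiteness theorem for $n=3$ \cite{Zhu}. Bru\`e, Pigati and Semola \cite{BPS} proved topological regularity and stability for three-dimensional spaces, and deduced that the cross-sections of tangent cones of four-dimensional limits are homeomorphic to spherical space forms.

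In the other direction, Perelman \cite{Perelman97} found closed $4$-manifolds with $\Ric\ge3$, volume bounded below and unbounded second Betti number, and Menguy \cite{Menguy} obtained infinite topological type with Euclidean volume growth. These examples are connected sums of standard pieces. They do not decide whether \eqref{eq:class} constrains finer invariants, such as torsion, the cohomology ring, the rational homotopy type or the Pontryagin classes, for instance once the Betti numbers are fixed.

We prove that, for simply connected spaces and below a fixed fraction of the dimension, there is no constraint at all.

\subsection{Manifolds with Euclidean volume growth}

We write $S^q_\eps$ for the round $q$-sphere of radius $\eps$, and $C(Z)$ for the metric cone over $Z$.

\begin{theorem}[Universality, open case]\label{thm:open}
For every $n\ge10$ there is $\eps=\eps(n)>0$ with the following property. Let $K$ be a simply connected countable CW complex with $2\dim K+6\le n$. Then $K$ is homotopy equivalent to a complete Riemannian $n$-manifold with $\Ric>0$ and Euclidean volume growth, whose unique blow-down is $\R^{n-3}\times C(S^2_\eps)$.
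\end{theorem}

Every smooth manifold has the homotopy type of a countable finite-dimensional complex. Hence we obtain a complete list of the simply connected homotopy types.

\begin{corollary}\label{cor:class}
A simply connected space is homotopy equivalent to a complete manifold with $\Ric\ge0$ and Euclidean volume growth if and only if it is homotopy equivalent to a countable finite-dimensional CW complex.
\end{corollary}

\begin{remark}
The complex $K$ need not be finite. For $n\ge12$, Moore spaces show that every countable abelian group, for instance $\mathbb Q$ or $\mathbb Q/\Z$, occurs as $\pi_2$. A countable wedge gives one manifold that has all finite simply connected complexes of dimension at most $(n-6)/2$ as homotopy retracts. In dimension three the only possibility is $\R^3$, even among $\mathrm{RCD}(0,3)$ manifolds \cite[Theorem 1.9]{BPS}.
\end{remark}

\begin{remark}
The asymptotic volume ratio in Theorem \ref{thm:open} is $\eps^2$, whatever $K$ is. By \cite{Perelman94} it cannot be close to $1$. The blow-down is an $(n-3)$-symmetric cone, one of the spaces shown to be topological manifolds in \cite[Theorems 1.6 and 1.7]{BPS}. Thus the regularity of such a limit does not restrict the homotopy type, in the above range, of the manifolds converging to it.
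\end{remark}

\subsection{Closed manifolds and topological stability}

For $0<\eps<1$ let $J^{d,q}_\eps$ be the completion of
\[
\big((0,\pi/2)\times S^d\times S^q,\ ds^2+\cos^2s\,g_{S^d}+\eps^2\sin^2s\,g_{S^q}\big)\,.
\]
This is the spherical join of $S^d$ and $S^q_\eps$. It is an Alexandrov space with curvature $\ge1$, homeomorphic to $S^{d+q+1}$.

\begin{theorem}[Universality, closed case]\label{thm:closed}
Let $m\ge2$ and $n\ge3m+3$. There is $\eps=\eps(m,n)>0$ such that, for every closed simply connected smooth $m$-manifold $M$, there are metrics $g_i$ on $M\times S^{n-m}$ with $\Ric_{g_i}\ge n-1$ and
\[
(M\times S^{n-m},g_i)\xrightarrow{\ \rm GH\ }J^{2m+2,\,n-2m-3}_\eps\,.
\]
In particular there is $v(n)>0$ such that each of these products has a metric with $\Ric\ge n-1$ and $\vol\ge v(n)$.
\end{theorem}

The essential point is that $\eps$ and $v(n)$ do not depend on $M$. If only the homotopy type is prescribed, the range extends almost to the middle dimension.

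\begin{theorem}\label{thm:skeleton}
Let $m\ge2$ and $n\ge2m+5$. There is $\eps=\eps(n)>0$ such that, for every simply connected finite complex $K$ of dimension at most $m$, there are a closed $n$-manifold $X$, an $(n-m)$-connected map $X\to K$, and metrics $g_i$ on $X$ with $\Ric_{g_i}\ge n-1$ that converge to $J^{n-3,2}_\eps$.
\end{theorem}

Consequently the finiteness and stability theorems of dimension three \cite{Zhu}, \cite[Theorem 1.11]{BPS} cannot be restored in high dimensions by bounding the Betti numbers, or even by fixing the homotopy type.

\begin{corollary}\label{cor:finite}
For a suitable $v(n)>0$, the class of closed simply connected $n$-manifolds with $\Ric\ge n-1$ and $\vol\ge v(n)$ contains:
\begin{itemize}
\item[(i)] for $n\ge11$, rational homology spheres whose second homology is any given finite abelian group;
\item[(ii)] for $n\ge21$, infinitely many pairwise non-homeomorphic manifolds that are homotopy equivalent to $\mathbb{CP}^3\times S^{n-6}$.
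\end{itemize}
\end{corollary}

The same freedom appears in the cross-sections of tangent cones, with uniform density.

\begin{corollary}\label{cor:cones}
Let $m\ge2$ and $n\ge3m+3$. There is $\theta(n)>0$ such that, for every closed simply connected $m$-manifold $M$, the manifold $M\times S^{n-m}\times S^2$ is the cross-section of a tangent cone of a noncollapsed Ricci limit space at a point of density at least $\theta(n)$.
\end{corollary}

\subsection{Strategy of proof}

All our manifolds are boundaries of disc bundles over a manifold with boundary $W$. Away from $\de W$ they are sphere bundles whose fibres have radius $\eps\phi$, for a positive function $\phi$ on $W$. If $\eps$ is small, positive Ricci curvature upstairs follows from two conditions on the base: its Bakry--\'Emery tensor is positive and its boundary is strictly convex.

In Section \ref{sec:handles} we show that these two conditions survive the deletion of a thin tube around a disc of codimension at least three. The modification is supported in an arbitrarily small neighbourhood of the disc. However, each deletion forces $\eps$ to be smaller, by an amount that depends on the geometry already present. Since an arbitrary homotopy type requires arbitrarily many deletions, this alone gives no volume bound.

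To obtain one, we start from a weighted half-space $\R^d\times[1,\infty)$ which is invariant under horizontal translations, has positive curvature, and has weight growing linearly with the height. We delete only cells dual to the cubes of the unit lattice, and only in one layer next to the boundary. Parallel cells can be deleted at the same time, so the number of rounds depends only on $d$, and the resulting metrics have finitely many local models. One value of $\eps$ then works for all patterns of deleted cubes, finite or infinite. This is carried out in Sections \ref{sec:lattice} and \ref{sec:fibres}.

The restriction on the codimension means that no cube of dimension at most two may be deleted. In Section \ref{sec:cubical} we prove that every simply connected homotopy type can be obtained in spite of this restriction and of the bounded height. Vector bundles over it can also be given uniformly bounded curvature. Section \ref{sec:proofs} combines these results.

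\subsection{Related literature}

Surgery in a manifold with a small sphere factor is due to Sha and Yang \cite{ShaYang}. For noncollapsed examples see \cite{Perelman97,Menguy,CN,Reiser}. Lott \cite{Lott} observed that positive Bakry--\'Emery curvature on a closed manifold $M$ gives positive Ricci curvature on $M\times S^q$ for large $q$. Such weighted metrics were built on simply connected spin $5$-manifolds by Reiser and Tripaldi \cite{RT}, and on homotopy spheres by W.-Q.~Li \cite{WQLi}. That route gives no volume bound independent of $M$.

The idea of letting an auxiliary sphere pay for a local change of the base is taken from Hupp, Naber and Wang \cite{HNW} and Zhou \cite{Zhou1,Zhou2}, who work in the collapsed setting. When the disc is a point, Proposition \ref{prop:handle} is close to the construction of holes in \cite{Zhou1}. Formula \eqref{eq:timechange} is the time change studied in \cite{HanSturm}. The expansion of the metric along the disc is as in the examples of Pan and Wei \cite{PanWei}, and our half-space is of the type used by Kasue and Washio \cite{KW}. Working one handle at a time in codimension three follows Gromov and Lawson \cite{GL}.

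On the topological side, we use the matching technique of discrete Morse theory \cite{Forman}, a cubical form of the rising water principle for complements \cite[Section 6.2]{GS}, and Mazur's argument for stable diffeomorphism \cite{Mazur}.

\subsection{Open questions}

Our results concern simply connected spaces in a stable range. We do not obtain explicit constants, and we have no reason to think that the dimension bounds are sharp.

\begin{question}
Does Corollary \ref{cor:class} extend to spaces with finite fundamental group? Does Theorem \ref{thm:closed} hold for manifolds with a fixed finite fundamental group $\Gamma$, with constants depending on $\Gamma$?
\end{question}

\begin{question}
Is there $v(n)>0$ such that every closed simply connected $n$-manifold that admits positive Ricci curvature also admits a metric with $\Ric\ge n-1$ and $\vol\ge v(n)$?
\end{question}

\section{Notation and terminology}

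\begin{tabular}{p{2.3cm}p{11cm}}
$q\ge2$ & Dimension of the sphere fibres\\
$\ell$ & Dimension of the base; $\ell=d+1$ from Section \ref{sec:lattice} on\\
$\Ric_\phi$ & Weighted Ricci tensor, see \eqref{eq:weighted}\\
$\II$ & Second fundamental form for the outer normal $\nu$, positive on a Euclidean ball\\
$S(E)$, $D(E)$ & Sphere and disc bundles of a vector bundle $E$\\
cube & Closed cube, of any dimension, of the unit lattice\\
$W_A$ & Smooth neighbourhood of a cubical complex $A$, see \eqref{eq:WA}\\
$H^*_c$ & Integral cohomology with compact supports
\end{tabular}

\section{Preliminaries}

\subsection{Weighted manifolds}

A \emph{weighted manifold} $(W^\ell,g,\phi)$ is a Riemannian manifold, possibly noncompact and with boundary, together with a smooth function $\phi>0$. We put $f:=-q\log\phi$ and
\begin{equation}\label{eq:weighted}
\Ric_\phi:=\Ric-q\,\frac{\Hess\phi}{\phi}=\Ric+\Hess f-\frac1q\,df\otimes df\,.
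\end{equation}
We call the structure \emph{admissible} if $\Ric_\phi>0$ on $W$ and $\II>0$ on $\de W$.

For $\tilde g=e^{2u}g$ we have
\begin{align}
\widetilde{\Ric}&=\Ric-(\ell-2)(\Hess u-du\otimes du)-(\Delta u+(\ell-2)|\nabla u|^2)g\,,\label{eq:conf}\\
\widetilde{\II}&=e^u(\II+\de_\nu u\,g)\,.\label{eq:confII}
\end{align}
If we also set $\tilde f=f+(\ell-2)u$, the terms containing $\Hess u$ cancel:
\begin{equation}\label{eq:timechange}
\begin{split}
\widetilde{\Ric}_{\tilde\phi}=\Ric_\phi&-(\Delta u-\langle\nabla f,\nabla u\rangle)g\\
&-\Big(1+\frac{\ell-2}q\Big)\big((\ell-2)du\otimes du+du\otimes df+df\otimes du\big)\,.
\end{split}
\end{equation}
Take $u=a\log U$. Since $\Delta u=a\Delta U/U-a|\nabla U|^2/U^2$, there are $a_0,C>0$, depending on $\ell$ and $q$, such that
\begin{equation}\label{eq:gain}
\widetilde{\Ric}_{\tilde\phi}\ge\Ric_\phi+\frac aU\big(-\Delta U-C|\nabla f||\nabla U|\big)g\qquad\text{for }0<a\le a_0\,.
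\end{equation}

\subsection{Corners and gluing}\label{sub:glue}

Suppose that two strictly convex faces meet along a compact corner, with interior angle in $(0,\pi)$. Then the corner can be rounded, inside any neighbourhood, so that the boundary is strictly convex. Indeed, let $t_1,t_2$ be the signed distances from the faces. For large $C$ the functions $e^{Ct_i}-1$ are strictly convex near the corner, and it suffices to replace their maximum by a regularized maximum.

The next lemma is Perelman's gluing theorem \cite{Perelman97}, see also \cite[Theorem A and Corollary B]{RW}. We recall the proof because we need it for a noncompact hypersurface.

\begin{lemma}\label{lem:glue}
Let two Riemannian manifolds with $\Ric>\kappa$ be glued by an isometry of their boundaries $\Sigma$, and assume $\II_1+\II_2>0$. Assume that $\Sigma$ is compact or, more generally, that the unit neighbourhoods of its points are covered by finitely many compact local models. Then the metric can be smoothed, by an arbitrarily $C^0$-small change supported near $\Sigma$, so that $\Ric>\kappa$.
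\end{lemma}

\begin{proof}
Near $\Sigma$ write the metric as $dt^2+g_t$. The form $B:=g'_{0^-}-g'_{0^+}$ is uniformly positive. Let $\eta_\delta$ be an even mollifier, supported in $[-\delta,\delta]$ and nonincreasing for $t\ge0$. Put $\vartheta(t):=\int_{-\infty}^t\eta_\delta$ and convolve $g_t$ with $\eta_\delta$ in the variable $t$.

For $|t|\le\delta$, up to errors $O(\delta)$, the new metric is $g_0$ and its first derivative is $(1-\vartheta)g'_{0^-}+\vartheta g'_{0^+}$. Its second derivative is the analogous combination minus $\eta_\delta B$. The Ricci tensor is affine in $g''$ and in the tangential derivatives of $g'$, and quadratic in $g'$. Hence it equals
\[
(1-\vartheta)\Ric_{0^-}+\vartheta\Ric_{0^+}+\tfrac12\eta_\delta\,(B+\tr B\,dt^2)+O(\vartheta(1-\vartheta))+O(\delta)\,.
\]
Since $\vartheta(1-\vartheta)\le\delta\eta_\delta$, this exceeds $\kappa$ for small $\delta$. For $|t|\ge\delta$ the change is $O(\delta)$ in $C^2$, and we cut it off at a fixed small distance from $\Sigma$. All constants are uniform by the assumption on the local models.
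\end{proof}

\subsection{Bundles with small fibres}

Let $E\to W$ be a Euclidean vector bundle of rank $q+1$, with a metric connection of curvature $\Omega$. Consider the associated bundle with fibre $F$, where $F$ is either $S^q$ or a ball around a pole of $S^{q+1}$, and let $p=\dim F$. The connection defines a metric $g+\eps^2\phi^2g_F$ on the total space. On horizontal, vertical and mixed pairs of unit vectors its Ricci tensor is, respectively,
\begin{equation}\label{eq:bundle}
\begin{gathered}
\Ric_g-p\,\frac{\Hess\phi}\phi+O(\eps^2)\,,\\
\frac{(p-1)(\eps^{-2}-|\nabla\phi|^2)-\phi\Delta\phi}{\phi^2}+O(\eps^2)\,,\qquad O(\eps)\,.
\end{gathered}
\end{equation}
The errors are controlled by the dimensions and by bounds on $\log\phi$, $\nabla\phi$, $\Omega$ and $\nabla\Omega$. They vanish where the connection is flat. For constant $\phi$ this is \cite[9.70]{Besse}, and the general case follows from \eqref{eq:conf}, compare \cite[9.106]{Besse}. The fibres are umbilic and the O'Neill tensor is $O(\eps)$.

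\subsection{Small subsets of limit spaces}\label{sub:small}

Let $Y$ be an $n$-dimensional noncollapsed Ricci limit space and let $\Sigma\subset Y$ be closed with $\haus^{n-1}(\Sigma)=0$. Then every point of $Y\setminus\Sigma$ is joined to $\haus^n$-almost every point by a minimizing geodesic that avoids $\Sigma$, see \cite[Section 3]{CC2} and \cite[Appendix A]{KM}. In particular $Y$ is the completion of $Y\setminus\Sigma$ with its intrinsic distance. We will also use the convergence of volumes along noncollapsed sequences \cite[Theorem 5.9]{CC1}.

\section{Deleting a handle}\label{sec:handles}

This section contains the local modification on which the rest of the paper is based. A disc $Y\subset W$ is \emph{neat} if it meets $\de W$ transversally and exactly along $\de Y$. A point of the interior counts as a neat disc.

\begin{proposition}\label{prop:handle}
Let $(W^\ell,g,\phi)$ be admissible. Let $Y\subset W$ be a compact neat disc of codimension $c\ge3$, and let $O$ be an open neighbourhood of $Y$. Let $W_Y$ be obtained by deleting a tubular neighbourhood of $Y$ and rounding the corner, all inside $O$. Then $W_Y$ has an admissible structure that agrees with $(g,\phi)$ outside a compact subset of $O$.
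\end{proposition}

By the uniqueness of tubular neighbourhoods and of roundings, we are free to choose the tube as thin as we like. We may also move $Y$ by an isotopy inside $O$. We first treat a model problem. Put $j:=\ell-c$.

\subsection{A model neck}

\begin{lemma}\label{lem:neck}
If $0<\alpha<\alpha_0(\ell,q)$, there are $s_0\in(0,1)$ and smooth functions $h>0$ and $f_*$ on $[s_0,\infty)$ such that:
\begin{itemize}
\item[(i)] $h=s/(1+\alpha)$ and $f_*=-(\ell-2)\alpha\log s$ for $s\ge1$;
\item[(ii)] the metric $ds^2+h^2g_{S^{c-1}}+s^{-2\alpha}g_{\R^j}$ with potential $f_*$ is admissible.
\end{itemize}
\end{lemma}

\begin{proof}
Set $k:=h'/h$, $w:=-f_*'$ and $H:=(c-1)k-j\alpha/s+w$. The eigenvalues of $\Ric_\phi$ in the directions of $\de_s$, $S^{c-1}$ and $\R^j$ are
\begin{gather*}
R_1=-H'-(c-1)k^2-\frac{j\alpha^2}{s^2}-\frac{w^2}q\,,\\
R_2=-k'-Hk+\frac{c-2}{h^2}\,,\qquad R_3=\frac{\alpha(sH-1)}{s^2}\,.
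\end{gather*}
The boundary is strictly convex if $k(s_0)<0$. For the functions in (i), considered on all of $(0,\infty)$, we have $sH=c-1+(c-2)\alpha$. Therefore
\[
s^2R_1=(c-2)\alpha-O(\alpha^2)\,,\quad s^2R_2=(c-2)\alpha(1+\alpha)\,,\quad s^2R_3=(c-2)\alpha(1+\alpha)\,.
\]
These are positive for small $\alpha$, because $c\ge3$. We now change $k$ and $w$ twice, each time recovering $h$ and $f_*$ by integration from $s=1$.

\emph{Step 1: making the sphere thin.} Let $0\le\psi\le1$ be smooth, with $\psi=1$ for $s\le1/2$ and $\psi=0$ for $s\ge1$. Replace $k$ by $(1+\eta\psi)/s$, where $0<\eta<1$. This decreases $h$, so the term $(c-2)/h^2$ increases. All the other terms change by $O(\eta)s^{-2}$. For small $\eta$ the three eigenvalues remain positive, and now $h(s)/s\to0$ as $s\to0$.

\emph{Step 2: turning the boundary.} Let $s_1,\delta\in(0,1/2)$ and $s_0:=(1-\delta)s_1$. Define
\[
\omega(s):=\frac1{s_1}\exp\Big(\frac1\delta-\frac1{1-s/s_1}\Big)\quad\text{on }[s_0,s_1)\,,\qquad\omega:=0\quad\text{on }[s_1,\infty)\,.
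\]
Then $0\le\omega\le1/s_1=\omega(s_0)$ and $-\omega'\ge\omega/(\delta^2s_1)$. Replace $k$ by $k-5\omega$ and $w$ by $w+(5c-4)\omega$, so that $H$ becomes $H+\omega$. We get $k(s_0)<0$, and $R_3$ does not decrease. The change in $R_1$ is at least $(\delta^{-2}-C)\omega/s_1$, with $C$ independent of $\delta$ and $s_1$. We fix $\delta$ so that this is nonnegative. Finally, on $[s_0,s_1]$ we have
\[
s_1^2R_2\ge-C(\delta)+(c-2)s_1^2/h^2\,,
\]
and $h/s_1\to0$ uniformly on this interval as $s_1\to0$. So $R_2>0$ if $s_1$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{prop:handle}}

After an isotopy, $Y$ meets $\de W$ orthogonally. Choose a tubular neighbourhood $Y\times B^c\subset O$, with coordinates $(y,z)$, such that $\de W$ corresponds to $\de Y\times B^c$ and $g=g_Y+|dz|^2$ at the points of $Y$. With $r:=|z|$ we then have
\[
g=g_Y+|dz|^2+O(r)\,,\qquad\de_\nu r=O(r)\quad\text{on }\de W\,.
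\]

\emph{Step 1: a time change.} Since $c\ge3$,
\[
-\Delta r^{-1/2}\ge\tfrac14r^{-5/2}-O(r^{-3/2})\,.
\]
Let $\chi\ge0$ be a cut-off function supported in the tube and equal to $1$ near $Y$. Set $U:=1+\delta\chi r^{-1/2}$ and, on $W\setminus Y$,
\[
g_1:=U^{2a}g\,,\qquad f_1:=f+(\ell-2)a\log U\,.
\]
There is $r_0>0$, independent of $a$ and $\delta$, such that on $\{r\le r_0\}$ the bracket in \eqref{eq:gain} is nonnegative. On the same set $|\de_\nu\log U|\le|\de_\nu r|/(2r)\le C$ along $\de W$. Fix $a\le a_0$ so small that \eqref{eq:confII} gives strict convexity on $\{r\le r_0\}$, and that $\alpha:=a/(2-a)<\alpha_0$. On $\{r\ge r_0\}$ the change is compactly supported and tends smoothly to zero with $\delta$. We fix $\delta$ so that $(g_1,f_1)$ is admissible on $W\setminus Y$.

\emph{Step 2: inserting the neck.} For a small $\tau>0$ introduce the variable
\[
s:=\tau^{-1}(1+\alpha)\delta^a\,r^{1/(1+\alpha)}\,.
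\]
On the region $\{s_0\le s\le4\}$ we have, as $\tau\to0$,
\begin{align*}
\tau^{-2}g_1&=ds^2+\frac{s^2}{(1+\alpha)^2}\,g_{S^{c-1}}+s^{-2\alpha}L^2g_Y+o(1)\,,\\
f_1&=-(\ell-2)\alpha\log s+f|_Y+C_\tau+o(1)\,.
\end{align*}
Here $C_\tau$ is a constant, $L=L(\tau)\to\infty$, and the errors are measured in $C^2$ with respect to $ds^2+g_{S^{c-1}}+L^2g_Y$.

Delete $\{s<s_0\}$. On $\{s_0\le s\le1\}$ use the metric and the potential
\[
\tau^2\big(ds^2+h^2g_{S^{c-1}}+s^{-2\alpha}L^2g_Y\big)\,,\qquad f_*+f|_Y+C_\tau\,,
\]
given by Lemma \ref{lem:neck}. On $\{s\ge2\}$ keep $(g_1,f_1)$, and interpolate on $\{1\le s\le2\}$ with a fixed cut-off function of $s$.

For the metric $L^2g_Y$, the curvature of $Y$, the second fundamental form of $\de Y$ and the derivatives of $f|_Y$ tend to zero. After rescaling by $\tau^{-2}$, we therefore have $\Ric_\phi\ge c_0$ on $\{s_0\le s\le4\}$ and $\II\ge c_0$ on the new face $\{s=s_0\}$, for some $c_0>0$ independent of $\tau$. The old face is strictly convex where $s\ge2$, and satisfies $\II=o(1)$ where $s\le2$.

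\emph{Step 3: convexity of the old face.} If $j=0$ we are done. Otherwise let $\zeta$ be smooth and compactly supported, with $\zeta(0)=0$ and $\zeta'(0)=-1$. Let $\psi\ge0$ be equal to $1$ for $s\le2$ and to $0$ for $s\ge3$. Multiply the metric by $e^{2u}$, where
\[
u:=\eta\,\psi(s)\,\zeta\big(L\operatorname{dist}_{g_Y}(y,\de Y)\big)\,.
\]
In the rescaled metric $u$ is $O(\eta)$ in $C^2$. On the old face $u=0$ and $\de_\nu u\ge0$, and $\de_\nu u\ge c_1\eta$ where $s\le2$, with $c_1>0$ independent of $\tau$ and $\eta$. Choose first $\eta$ and then $\tau$ small. By \eqref{eq:confII} both faces are strictly convex, and $\Ric_\phi$ remains positive. The faces meet at a right angle, and we round the corner as in Section \ref{sub:glue}.\qed

\section{Uniform metrics on perforated half-spaces}\label{sec:lattice}

The aim of this section is to apply Proposition \ref{prop:handle} to arbitrarily many handles with uniform estimates. We use coordinates $x=(y,t)$ on $\R^\ell=\R^d\times\R$, and we regard $A_+:=\R^d\times[0,\infty)$ as a cubical complex.

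\begin{definition}
A subcomplex $A\subset A_+$ is \emph{perforated} if it contains $\R^d\times[1,\infty)$ and all cubes of $A_+$ of dimension at most two.
\end{definition}

\subsection{The background metric}

For functions $\lambda,\phi$ of $s$, consider the metric $ds^2+\lambda^2g_R$, where $g_R$ is the metric of $S^d_R$, or the flat metric of $\R^d$ if $R=\infty$. The eigenvalues of $\Ric_\phi$ are
\begin{equation}\label{eq:warped}
-d\,\frac{\lambda''}\lambda-q\,\frac{\phi''}\phi\,,\qquad
-\frac{\lambda''}\lambda-(d-1)\frac{\lambda'^2}{\lambda^2}-q\,\frac{\lambda'\phi'}{\lambda\phi}+\frac{d-1}{R^2\lambda^2}\,.
\end{equation}
Our \emph{background} is the half-space $\R^d\times[1,\infty)$ with $R=\infty$ and
\begin{equation}\label{eq:background}
\lambda_\infty:=1+bs^{-1/2}\,,\qquad\phi_\infty:=s+\tfrac12s^{1/2}\,,\qquad b:=\frac1{10d}\,.
\end{equation}
For $s\ge1$ we have $-\phi_\infty''/\phi_\infty\ge s^{-5/2}/12$ and $s\phi_\infty'/\phi_\infty\ge5/6$. Since $q\ge2$, the two eigenvalues are at least
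\[
\Big(\frac16-\frac3{40}\Big)s^{-5/2}\qquad\text{and}\qquad\frac b{\lambda_\infty}\Big(\frac56-\frac34-\frac1{40}\Big)s^{-5/2}\,.
\]
As $\lambda'_\infty<0$, the background is admissible.

We also need a compact version. Let $\chi$ be a cut-off function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $1\le s\le\pi R/2$ put
\[
\lambda_R:=\cos\frac sR\,\Big(1+b\chi\Big(\frac sR\Big)s^{-1/2}\Big)\,,\qquad
\phi_R:=R\sin\frac sR\,\Big(1+\frac12\chi\Big(\frac sR\Big)s^{-1/2}\Big)\,.
\]
These functions define a smooth weighted metric on a closed $\ell$-disc $\mathbb D_R$, with boundary $\{s=1\}$.

\begin{lemma}\label{lem:disc}
As $R\to\infty$ the following hold.
\begin{itemize}
\item[(i)] Based at any boundary point, $\mathbb D_R$ converges smoothly to the background.
\item[(ii)] $\Ric_\phi\ge(d+q-o(1))R^{-2}$ on $\mathbb D_R$.
\item[(iii)] $\phi_R\le2R$, and $|\nabla\phi_R|$ and $\phi_R\Delta\phi_R$ are bounded uniformly in $R$.
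\end{itemize}
\end{lemma}

\begin{proof}
Items (i) and (iii) are read off from the formulas. For the pair $\cos(s/R)$, $R\sin(s/R)$, both eigenvalues in \eqref{eq:warped} equal $(d+q)R^{-2}$. This gives (ii) on $\{s\ge\eta R\}$ for every fixed $\eta>0$.

For $s\le R/2$, express \eqref{eq:warped} through logarithmic derivatives. Those of $\cos(s/R)$ and of $\sin(s/R)/s$ are $O(s/R^2)$. Those of $\lambda_\infty$ and of $\phi_\infty/s$ are $O(s^{-3/2})$. So each eigenvalue is the corresponding eigenvalue of the background, plus $(d+q)R^{-2}$, plus an error $O(R^{-2}s^{-1/2})$. If $s\le\eta R$ with $\eta$ small, the error is dominated by the first term, which is at least a positive multiple of $s^{-5/2}$.
\end{proof}

\subsection{Neighbourhoods of cubical complexes}

Fix an even smooth function $\beta$ which is nonincreasing on $[0,\infty)$, equals $1$ on $[0,1/8]$, vanishes on $[3/8,\infty)$, and satisfies $\beta(\tau)+\beta(1/2-\tau)=1$ on $[0,1/2]$. For a cube $\sigma$ with centre $x^\sigma$ let
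\[
\beta_\sigma(x):=\prod_i\beta(x_i-x^\sigma_i)\,,\qquad O_\sigma:=x^\sigma+(-\tfrac12,\tfrac12)^\ell\,.
\]
The functions $\beta_\sigma$ form a partition of unity on $\R^\ell$. For a subcomplex $A\subset\R^\ell$ define
\begin{equation}\label{eq:WA}
\begin{gathered}
G_A:=\sum_{\sigma\not\subset A}\beta_\sigma\,,\qquad F_A:=\sum_i\sin^2(\pi x_i)+(\ell+1)G_A\,,\\
W_A:=\{F_A\le\ell+\tfrac12\}\,.
\end{gathered}
\end{equation}
A cube with a face missing from $A$ is itself missing. Hence $G_A$ does not decrease when one coordinate moves from an integer to an adjacent half-integer. It follows that the critical points of $F_A$ are exactly the centres of the cubes. The point $x^\sigma$ is nondegenerate of index $\dim\sigma$, and it lies in $W_A$ if and only if $\sigma\subset A$. So $W_A$ is a smooth domain, and it contains $A$.

Let $\Pi:\R^\ell\to\R^\ell$ act in each coordinate by the continuous function that equals $k$ on $[k-3/8,k+3/8]$, for $k\in\Z$, and is affine in between.

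\begin{lemma}\label{lem:nbhd}
\begin{itemize}
\item[(i)] $\Pi$ maps $\{G_A<1\}$ into $A$, and $\Pi:W_A\to A$ is a proper homotopy equivalence.
\item[(ii)] Let $A'$ be obtained from $A$ by removing a maximal cube $\sigma$. There is a neat disc $Y\subset W_A\cap O_\sigma$ of codimension $\dim\sigma$ such that $W_{A'}$ is diffeomorphic to $(W_A)_Y$, by a map equal to the identity outside a compact subset of $O_\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\Pi(x)$ lies in the relative interior of $\sigma$, then every cube $\sigma'$ with $\beta_{\sigma'}(x)>0$ contains $\sigma$. So $\sigma\not\subset A$ implies $G_A(x)=1$. Along the segment from $x$ to $\Pi(x)$ each coordinate moves towards a nearest integer. This homotopy has bounded tracks, preserves each cube and does not increase $F_A$, which proves (i).

For (ii) consider $F_A+\tau(\ell+1)\beta_\sigma$, $0\le\tau\le1$. These functions are convex combinations of $F_A$ and $F_{A'}$, so they have the same critical points. They agree outside a compact subset of $O_\sigma$. The level $\ell+1/2$ is regular except at the single time when the critical value at $x^\sigma$ crosses it. Away from that time the sublevel set moves by an isotopy supported in $O_\sigma$. At that time, since $\beta_\sigma=1$ near $x^\sigma$, it loses a tubular neighbourhood of the ascending disc of $x^\sigma$.
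\end{proof}

\subsection{Finitely many local models}

The domain $W_{A_+}$ lies above the graph of a $\Z^d$-periodic function with values in $(-1/2,0)$. We identify it with the background half-space by a diffeomorphism that commutes with $\Z^d$ and is given by $s=t+2$ for $t\ge0$.

\begin{proposition}\label{prop:uniform}
One can assign to every perforated complex $A$ an admissible structure $(g_A,\phi_A)$ on $W_A$ so that:
\begin{itemize}
\item[(i)] it agrees with the background outside the sets $O_\sigma$, where $\sigma$ ranges over the cubes of $A_+$ missing from $A$, and in particular on $\{t\ge1\}$;
\item[(ii)] for every $r>0$, the restrictions to $\{|y|<r\}$ of all $\Z^d$-translates of all triples $(F_A,g_A,\phi_A)$ form a finite set.
\end{itemize}
\end{proposition}

\begin{proof}
Say that two cubes have the same \emph{type} if they differ by a horizontal translation. The missing cubes have centres at height $0$ or $1/2$, so they have at most $2^{d+1}$ types. Order the types by decreasing dimension, and pass from $A_+$ to $A$ in as many rounds, removing in each round all the missing cubes of one type. When $\sigma$ is removed, it is maximal in the current complex and has dimension at least three. The sets $O_\sigma$ of a given round are pairwise disjoint.

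Before the first round (i) and (ii) hold, because the background is periodic. Suppose that they hold before some round, for the current complexes of all $A$. Up to translation there are then finitely many possibilities for the restriction of the current triple to a set $O_\sigma$ of this round. For each possibility we choose, once and for all, a disc and a diffeomorphism as in Lemma \ref{lem:nbhd}(ii) and a modification as in Proposition \ref{prop:handle}. This gives an admissible structure on the new domain in $O_\sigma$, equal to the old one outside a compact subset of $O_\sigma$. We make all these replacements at once.

The new triple on $\{|y|<r\}$ is determined by the old triple on a larger such set and by the list of nearby cubes removed in this round. So (ii) is preserved, and so is (i).
\end{proof}

By (ii) and compactness, on $W_A\cap\{t\le4\}$ the metric $g_A$ is uniformly equivalent to the Euclidean one, all derivatives of $g_A$ and $\log\phi_A$ are bounded, and $\Ric_\phi$ and $\II$ have positive lower bounds. \emph{All these bounds depend only on $d$ and $q$.}

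\section{Closing the fibres}\label{sec:fibres}

We now pass from an admissible base to a manifold without boundary. For a vector bundle $E\to W$ put
\[
X(E):=\de D(E)=S(E)\cup D(E|_{\de W})\,.
\]
We refer to the second piece as the \emph{cap}.

\begin{proposition}\label{prop:cap}
Given $\ell$, $q$ and $\Lambda\ge1$, there is $\eps_0>0$ with the following property. Let $(W^\ell,g,\phi)$ be admissible, and let $E\to W$ have rank $q+1$ and a metric connection with curvature $\Omega$. Suppose that $W=W'\cup W''$, with $W',W''$ open and $\de W\subset W'$, and that:
\begin{itemize}
\item[(a)] on $W'$ we have $\Ric_\phi\ge\Lambda^{-1}$, $\Lambda^{-1}\le\II\le\Lambda$, and the norms of $\mathrm{Rm}$, $\log\phi$, $\nabla\phi$, $\Hess\phi$, $\Omega$, $\nabla\Omega$ are at most $\Lambda$;
\item[(b)] on $W''$ we have $\Omega=0$, $|\nabla\phi|\le\Lambda$ and $\phi\Delta\phi\le\Lambda$.
\end{itemize}
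Then for $\eps\le\eps_0$ the metric $g+\eps^2\phi^2g_{S^q}$ on $S(E)$ extends continuously by a smooth metric on the cap, so that:
\begin{itemize}
\item[(i)] $\Ric\ge(2\Lambda)^{-1}$ on the cap and over $W'$;
\item[(ii)] over $W''$ the Ricci tensor is the direct sum of $\Ric_\phi$ and of a vertical part which is at least $1/(2\eps^2\phi^2)$;
\item[(iii)] the sum of the second fundamental forms of the two pieces is positive.
\end{itemize}
\end{proposition}

\begin{proof}
On $S(E)$, items (i) and (ii) follow from \eqref{eq:bundle} with $p=q\ge2$. Below, $C$ depends only on $\ell,q,\Lambda$.

Put $\Sigma:=\de W$ and $\psi:=\sqrt2\,\eps\phi$. Regard the fibre of the cap as the ball $\{\vartheta\le\pi/4\}$ in $S^{q+1}$, and consider the connection metric
\[
\hat g:=g_\Sigma+\psi^2\big(d\vartheta^2+\sin^2\vartheta\,g_{S^q}\big)\,.
\]
It induces the required metric on $\{\vartheta=\pi/4\}$. By \eqref{eq:bundle} and the Gauss equation, its Ricci tensor is at least $-C$ on horizontal vectors, at least $q\psi^{-2}-C$ on vertical vectors, and $O(\eps)$ on mixed pairs.

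We use on the cap the metric $e^{2u}\hat g$, where
\[
u:=\kappa\psi^2\big(\cos\vartheta-\cos(\pi/4)\big)\,.
\]
The function $\vartheta$ is constant along horizontal curves. For fixed $\kappa$ this gives $u=O(\eps^2)$, $|\nabla u|=O(\eps)$ and
\[
\Hess u=-\kappa\cos\vartheta\,\hat g|_{\rm vertical}+O(\eps)\,.
\]
By \eqref{eq:conf}, the conformal change adds at least $\kappa(q+1)\cos\vartheta-O(\eps)$ to the Ricci tensor in every direction. We fix $\kappa$ with $\kappa(q+1)/\sqrt2\ge C+2$. Then (i) holds on the cap for small $\eps$. As $u=0$ on the boundary, the two pieces still induce the same metric there.

The second fundamental form of the cap is $\psi^{-1}$ on vertical vectors and zero otherwise, up to $O(\eps)$. That of $S(E)$ is $\II_\Sigma$ on horizontal vectors, $\de_\nu\phi/\phi$ on vertical vectors, and $O(\eps)$ on mixed pairs. Their sum is positive for small $\eps$.
\end{proof}

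\section{Cubical models of homotopy types}\label{sec:cubical}

In this section we show that perforated complexes realize every simply connected homotopy type. No curvature is involved. Let $\Gr$ be the Grassmannian of oriented $(q+1)$-planes in $\R^{q+m+3}$. It classifies oriented bundles of rank $q+1$ over $m$-dimensional complexes. For $m,q\ge2$ we have $\pi_1(\Gr)=0$ and $\pi_2(\Gr)=\Z/2$.

\begin{proposition}\label{prop:model}
Let $m\ge2$ and let $K$ be a simply connected countable complex of dimension at most $m$.
\begin{itemize}
\item[(i)] Suppose that $K$ is finite and $d\ge2m+2$, and let $\xi$ be an oriented bundle of rank $q+1$ over $K$. There is a perforated complex $A\simeq K$ that misses only finitely many cubes of $A_+$. Moreover $\xi$ is classified by a map $\gamma:A\to\Gr$ which is $L(m,d,q)$-Lipschitz on each cube, and takes one constant value on $\{t\ge1\}$ and outside a compact set.
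\item[(ii)] If $d\ge2m+3$, there is a perforated complex $A\simeq K$ with $H^*_c(A)=0$.
\end{itemize}
\end{proposition}

\subsection{Elementary moves}

An \emph{expansion} adds to a complex a new cube $\sigma$ together with a new face of codimension one, all other faces of $\sigma$ being present. Its inverse is a \emph{collapse}. An \emph{attachment} adds one cube whose boundary is present. We write $B\nearrow B'$ if $B'$ is obtained from $B$ by finitely many expansions and attachments of cubes of dimension at least three.

We will often use the following \emph{product rule}. A sequence of expansions and attachments from $B$ to $B'$, multiplied by an edge $I$, leads from $(B'\times\de I)\cup(B\times I)$ to $B'\times I$. It consists of expansions and of attachments of one dimension higher.

An \emph{interior cube} of a region is a cube of the region that is not contained in its boundary.

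\begin{lemma}\label{lem:box}
A $k$-dimensional lattice box is obtained from its boundary by expansions and one attachment of a $k$-cube.
\end{lemma}

\begin{proof}
The case $k=0$ is clear. Write the box as $Q\times[0,r]$. For $i=0,\dots,r-2$ fill the layer $Q\times[i,i+1]$ by adding the pairs $\sigma\times\{i+1\}$, $\sigma\times[i,i+1]$, where $\sigma$ runs through the interior cubes of $Q$ in order of increasing dimension. Fill the last layer by induction and the product rule.
\end{proof}

For $S\subset\R^e$ let $B(S)$ be the union of the cubes all of whose vertices lie in $S$. We say that a function is \emph{monotone at} $p\in\Z^e$ if on $p+[-1,1]^e$ it is strictly increasing in one of the variables $\pm x_i$.

\begin{lemma}\label{lem:morse}
Let $F_\tau$, $0\le\tau\le1$, be a continuous family of continuous functions on $\R^e$, and suppose that the sets $S_\tau:=\{F_\tau\le0\}$ are uniformly bounded.
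\begin{itemize}
\item[(i)] If each $F_\tau$ is monotone at all its zeros in $\Z^e$, then $B(S_0)$ and $B(S_1)$ are related by finitely many expansions and collapses. Only expansions occur if $F_\tau$ is nonincreasing in $\tau$.
\item[(ii)] Let $F_\tau=F_0-\tau$. Suppose that monotonicity fails at just one zero $p$, at a time $\tau\in(0,1)$, and that on $p+[-1,1]^e$ this function $F_\tau$ is a positive multiple of
\[
-\sum_{i\le k}(x_i-p_i)^2+\sum_{i>k}(x_i-p_i)^2\,.
\]
Then $B(S_1)$ is obtained from $B(S_0)$ by expansions and one attachment of a $k$-cube.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\tau$ and a set $S$ of lattice points with $\{F_\tau<0\}\cap\Z^e\subset S\subset S_\tau$. Let $p\notin S$ be a zero of $F_\tau$ in $\Z^e$, and suppose that $F_\tau$ increases with $x_i$ near $p$. The cubes of $B(S\cup\{p\})$ not in $B(S)$ contain $p$ and do not contain $p+e_i$. If such a cube $\sigma$ lies in $\{x_i=p_i\}$, then $F_\tau<0$ at the vertices of $\sigma-e_i$. So $\sigma+[-1,0]e_i$ is also a new cube. All the new cubes are matched in this way, and adding the pairs in order of increasing dimension is a sequence of expansions.

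Adding the zeros one at a time, we see that $B(S)$ expands to $B(S_\tau)$. For $\tau'$ near $\tau$, the set $S_{\tau'}\cap\Z^e$ is of the above form. Item (i) follows by compactness of $[0,1]$. In (ii), the new cubes at the exceptional point are the interior cubes of $p+[-1,1]^k\times\{0\}$, and Lemma \ref{lem:box} applies.
\end{proof}

\subsection{A telescope in the lattice}

For an integer $r$ let $Q_r:=[-r,r]^e\times[0,r]$. Note that the origin lies on $\de Q_r$.

\begin{lemma}\label{lem:telescope}
Let $K$ be as in Proposition \ref{prop:model} and let $e\ge2m+1$. There are finite subcomplexes $\{0\}=T_0\subset T_1\subset\cdots$ of $\R^{e+1}$ such that $\bigcup_jT_j\simeq K$ and, for each $j$ and all large $r$,
\begin{equation}\label{eq:cofill}
T_j\subset Q_r\,,\qquad T_j\cap\de Q_r=\{0\}\,,\qquad T_j\cup\de Q_r\nearrow Q_r\,.
\end{equation}
If $K$ is finite, the sequence is eventually equal to a complex $T$. In this case we can also arrange that a given homotopy class of maps $K\to\Gr$ has a representative on $T$ which is $1$-Lipschitz on each cube.
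\end{lemma}

\begin{proof}
\emph{Step 1: smooth domains.} We may assume that $K$ has one $0$-cell and no $1$-cells. For $m\ge3$ this follows by collapsing a maximal tree and trading $1$-cells for $3$-cells. For $m=2$ the complex $K$ is homotopy equivalent to a wedge of $2$-spheres. Exhaust $K$ by finite subcomplexes $K_i$, starting from a point and adding one cell at a time.

There are compact smooth domains $N_0\subset N_1\subset\cdots$ in $\R^e$ and homotopy equivalences $N_i\simeq K_i$, compatible with the inclusions, as follows. The domain $N_0$ is the unit ball, and $N_{i+1}$ is obtained from $N_i$ by adding a collar and one handle, whose index $k\in[2,m]$ is the dimension of the new cell. Indeed, $N_i$ has a spine of dimension at most $m$ and $e\ge2m+1$. By general position the attaching map is represented by an embedded sphere in $\de N_i$, which bounds an embedded disc in the complement of $N_i$.

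Choose a proper smooth function $F^i$ with $N_i=\{F^i\le0\}$ and $N_{i+1}=\{F^i\le1\}$, such that $0$ and $1$ are regular values and there is just one critical point between them, nondegenerate of index $k$. Compose $F^i$ with a diffeomorphism supported near that point. By the Morse lemma we can arrange that the point has rational coordinates, and that near it $F^i$ is a constant plus a positive multiple of the standard diagonal quadratic form.

\emph{Step 2: discretization.} Let $\rho$ be a large integer such that the critical point of $F^i(x/\rho)$ is a lattice point. This function is monotone at every other lattice point where its value lies in $[0,1]$. Near the critical point this is seen from the quadratic form. Elsewhere it holds because the gradient of $F^i$ is bounded away from zero and uniformly continuous. By Lemma \ref{lem:morse}(ii), $B(\rho N_{i+1})$ is obtained from $B(\rho N_i)$ by expansions and one attachment of a cube of dimension $k\ge2$.

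By Lemma \ref{lem:morse}(i), applied with $\rho$ as the parameter, the complexes $B(\rho N_i)$ for all large real $\rho$ are related by expansions and collapses. The same lemma shows that $\{0\}$ expands to $B(\rho N_0)$. We alternate between adding a handle and increasing the scale. This gives a sequence $B_0=\{0\},B_1,B_2,\dots$ of finite subcomplexes of $\R^e$, in which each step is an expansion, a collapse, or an attachment of dimension at least two. If $K$ is finite, the sequence is finite and we use a single scale $\rho$, as large as we wish.

To identify the homotopy types, write $N^\tau:=\{F^i\le\tau\}$. For small $\eta$ and large $\rho$,
\[
\rho^{-1}B(\rho N^{-2\eta})\subset N^{-\eta}\subset\rho^{-1}B(\rho N_i)\subset N^\eta\,.
\]
The composition of the first two inclusions is a homotopy equivalence by Lemma \ref{lem:morse}(i). So is the composition of the last two. Hence all three are homotopy equivalences. Thus $x\mapsto x/\rho$ identifies $B(\rho N_i)$ up to homotopy with a collared copy of $N_i$. These maps commute up to homotopy with the inclusions between consecutive $B_j$. So the sequence of moves from $B(\rho N_i)$ to $B(\rho'N_{i+1})$ induces the homotopy class of $K_i\subset K_{i+1}$.

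\emph{Step 3: the telescope.} Put
\[
T_j:=\bigcup_{i\le j}B_i\times\{i\}\ \cup\ \bigcup_{i<j}(B_i\cap B_{i+1})\times[i,i+1]\,.
\]
Then $T_j$ deformation retracts onto $B_j\times\{j\}$, and by Step 2 the union of the $T_j$ is homotopy equivalent to $K$. If $K$ is finite, the map $(x,\tau)\mapsto x/\rho$ is a homotopy equivalence from $T$ to a collared copy of the last domain. Its composition with a fixed smooth map to $\Gr$ is $1$-Lipschitz on each cube when $\rho$ is large.

It remains to prove the last assertion in \eqref{eq:cofill}. Take $r>j$ with $B_0,\dots,B_j\subset(-r,r)^e$, and for this argument set $B_i:=\emptyset$ for $i>j$. We fill the layers of $Q_r$ from the bottom. Suppose that level $i\le r-2$ is already full.

If $B_{i+1}\supset B_i$, we first add the cubes $\sigma\times[i,i+1]$ for $\sigma$ in $B_{i+1}$ but not in $B_i$. This is an expansion or an attachment of dimension at least three. In all cases we then add the pairs $\sigma\times\{i+1\}$, $\sigma\times[i,i+1]$ for the interior cubes $\sigma$ of $[-r,r]^e$ that are not in $B_{i+1}$, in order of increasing dimension. These are expansions. The last layer is filled by Lemma \ref{lem:box} and the product rule, with one attachment of dimension $e+1$.
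\end{proof}

\subsection{Proof of Proposition \ref{prop:model}}

\emph{Step 1: a complex of the right homotopy type.} We define subcomplexes $\mathcal T\subset\mathcal Q\subset\R^d$. In case (i) take $e=d-1$, $\mathcal T:=T$ and $\mathcal Q:=Q_r$, with $r$ large. In case (ii) take $e=d-2$ and
\[
\mathcal T:=\bigcup_{j\ge0}T_j\times[j,\infty)\,,\qquad\mathcal Q:=\bigcup_{j\ge0}Q_{r_j}\times[j,\infty)\,,
\]
where the $r_j$ increase and \eqref{eq:cofill} holds in $Q_{r_j}$ for both $T_j$ and $T_{j+1}$. Let $\mathcal O$ be the closure of $\R^d\setminus\mathcal Q$, and put
\[
\mathcal U:=\big(\R^d\times[1,\infty)\big)\cup\big(\mathcal O\times[0,1]\big)\,,\qquad A_0:=\mathcal U\cup\big(\mathcal T\times\{0\}\big)\,.
\]
The complex $\mathcal U$ is contractible. It meets $\mathcal T\times\{0\}$ in a point in case (i), and in a ray in case (ii). Hence $A_0\simeq\mathcal T\simeq K$.

In case (ii), each of $\mathcal U$, $\mathcal T$ and the ray is preserved by positive translations in a coordinate that is bounded below on it. Their one-point compactifications are therefore contractible, and Mayer--Vietoris gives $H^*_c(A_0)=0$.

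\emph{Step 2: filling the half-space.} In case (i), \eqref{eq:cofill} lets us add all the missing cubes of height $0$. The remaining cubes are $\sigma\times[0,1]$, with $\sigma$ interior to $\mathcal Q$. They are added by Lemma \ref{lem:box} and the product rule. Thus $A_0\nearrow A_+$.

In case (ii) we fill $A_+$ in four stages. At height $0$ we first add, for each $j\ge1$, the cubes $\sigma\times\{j\}$ with $\sigma$ interior to $Q_{r_{j-1}}$ and not in $T_j$, using \eqref{eq:cofill}. Next we add, for each $j\ge0$, the cubes $\sigma\times[j,j+1]$ with $\sigma$ interior to $Q_{r_j}$ and not in $T_j$, using \eqref{eq:cofill} and the product rule. The same two stages, with $\{0\}$ in place of $T_j$, lead from $\mathcal O$ to $\R^d$. Multiplied by $[0,1]$, they add all the remaining cubes. Each of the four stages is a family, indexed by $j$, of independent finite sequences of moves allowed in $\nearrow$.

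\emph{Step 3: keeping the low-dimensional moves.} Among the moves of Step 2, perform only the expansions whose larger cube has dimension at most three. No cube of dimension at most two is added by an attachment, so all such cubes are still added, and in the same order. The retained expansions therefore remain valid, and they produce a perforated complex $A$ that deformation retracts onto $A_0$.

In case (i), only finitely many cubes of $A_+$ are missing from $A_0$, and hence from $A$. In case (ii), the relative complex of finitely supported cochains of each stage is a direct sum of finite acyclic complexes. Hence $H^*_c(A)=H^*_c(A_0)=0$, which proves (ii).

\emph{Step 4: the classifying map.} In case (i), Lemma \ref{lem:telescope} gives a classifying map on $\mathcal T$ that is $1$-Lipschitz on each cube. Extend it by a constant to $\mathcal U$, and then continuously to $A$. The cubes of $A$ outside $A_0$ have dimension at most three.

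Given $L$ and $k$, there is $L'$ such that every null-homotopic $L$-Lipschitz map $\de[0,1]^k\to\Gr$ has an $L'$-Lipschitz extension to $[0,1]^k$. If $\pi_k(\Gr)$ is finite, the extension can be chosen in any given homotopy class relative to the boundary. Indeed, by Arzel\`a--Ascoli each such map is uniformly close to one of finitely many, and close maps are joined by the geodesic homotopy.

Since $\Gr$ is connected and $\pi_1$ and $\pi_2$ are finite, we can deform the map relative to $A_0$, one skeleton at a time, until it is uniformly Lipschitz on the new cubes of dimension at most two. It still extends to $A$, so its restriction to the boundary of each new $3$-cube is null-homotopic. We fill these cubes with uniformly Lipschitz maps. The resulting map $\gamma$ is unchanged on $A_0$, so it classifies $\xi$.\qed

\section{Proofs of the main results}\label{sec:proofs}

We will use twice the following remark. If $E\to W$ has rank $q+1\ge3$, then $D(E)$ is obtained from $X(E)$ by attaching cells of dimension at least three. In particular $X(E)$ is simply connected whenever $W$ is.

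\subsection{Proof of Theorem \ref{thm:open}}

Let $q=2$ and $d=n-3$. Take $A$ from Proposition \ref{prop:model}(ii), and give $W_A$ the structure of Proposition \ref{prop:uniform}. Let $E$ be the trivial bundle of rank three and put $N:=X(E)=\de(W_A\times D^3)$.

\emph{Step 1: the metric.} The hypotheses of Proposition \ref{prop:cap} hold with $W'=\{t<4\}$, $W''=\{t>3\}$ and $\Lambda=\Lambda(n)$. Fix $\eps=\eps(n)<1$ accordingly. The metric on $N$ has finitely many local models near the gluing hypersurface, by Proposition \ref{prop:uniform}(ii). Lemma \ref{lem:glue} then gives a smooth complete metric with $\Ric>0$. On $\{s>6\}$ it is
\begin{equation}\label{eq:upper}
ds^2+\lambda_\infty^2|dy|^2+\eps^2\phi_\infty^2g_{S^2}\,.
\end{equation}

\emph{Step 2: the homotopy type.} By Poincar\'e--Lefschetz duality and Lemma \ref{lem:nbhd}(i),
\[
H_k(W_A\times D^3,N)\cong H_{k-3}(W_A,\de W_A)\cong H_c^{\ell+3-k}(A)=0\,.
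\]
Both $N$ and $W_A$ are simply connected. By Whitehead's theorem, $N\simeq W_A\simeq K$.

\emph{Step 3: the blow-down.} Formula \eqref{eq:upper} shows that $N$ has Euclidean volume growth. Its rescalings converge smoothly to the regular part $Y^\circ$ of $\R^d\times C(S^2_\eps)$. So any blow-down $Y$ contains $Y^\circ$ as an open subset, with the same local geometry, and $\Sigma:=Y\setminus Y^\circ$ consists of limits of points of $\{s\le6\}$, including the cap.

Each point of $\{s\le6\}$ is within bounded distance of $\{s=6\}$. To see this, move in the base to the image under $\Pi$, then to a vertex, and then upwards along edges of $A$. Since $g_A$ is uniformly equivalent to the Euclidean metric, the part of $\{s\le6\}$ in a ball of radius $R$ is covered by $C(R/r)^d$ balls of radius $r$, for $1\le r\le R$. Hence $\Sigma$ has locally finite $\haus^d$-measure, with $d=n-3$. By Section \ref{sub:small}, $Y$ is the completion of $Y^\circ$, that is, $Y=\R^{n-3}\times C(S^2_\eps)$.\qed

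\subsection{The compact construction}

Both results on closed manifolds follow from the next statement.

\begin{proposition}\label{prop:compact}
Let $m,q\ge2$, $d\ge2m+2$ and $n=d+q+1$. There is $\eps=\eps(m,d,q)>0$ with the following property. Let $K$ be a finite simply connected complex of dimension at most $m$, and let $\xi$ be a bundle of rank $q+1$ over $K$. Then there is a compact $(n+1)$-manifold $Z\simeq K$ such that:
\begin{itemize}
\item[(i)] $TZ$ is stably isomorphic to $\xi$, and $\de Z$ is simply connected;
\item[(ii)] $\de Z$ has metrics with $\Ric\ge n-1$ that converge to $J^{d,q}_\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the bundle.} Orient $\xi$ and take $A$ and $\gamma$ from Proposition \ref{prop:model}(i). On $W_A$ we have $G_A\le(\ell+\frac12)/(\ell+1)$. So $\gamma\circ\Pi$ is defined and uniformly locally Lipschitz on a neighbourhood of $W_A$ whose width depends only on $d$.

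Embed $\Gr$ in a Euclidean space, mollify $\gamma\circ\Pi$ at a small scale depending only on $m,d,q$, and project back to $\Gr$. We get a homotopic smooth map whose derivatives are bounded in terms of $m,d,q$. It is constant on $\{t\ge2\}$ and for large $|y|$. Let $E\to W_A$ be the pull-back of the tautological bundle with its connection. By Proposition \ref{prop:uniform}, $\Omega$ and $\nabla\Omega$ are bounded with respect to $g_A$ independently of $K$ and $\xi$.

\emph{Step 2: the base.} Outside a compact subset of $\{s\le4\}$, the weighted manifold $W_A$ is the background and $E$ is trivial.Use normal coordinates on $S^d_R$ and a cut-off function independent of $R$. By Lemma \ref{lem:disc}(i), for $R$ large depending on $A$ we can make $\mathbb D_R$ exactly equal to the background on a neighbourhood of this compact set. The change is supported in a fixed compact subset of $\{s<5\}$, and it tends smoothly to zero as $R\to\infty$. We then insert the corresponding piece of $(W_A,g_A,\phi_A,E)$.

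The result is a compact admissible manifold $W_R$ with a bundle $E$. Deleting a boundary point from $W_R$ gives a manifold diffeomorphic to $W_A\subset\R^\ell$. Thus $W_R\simeq K$ and $W_R$ is parallelizable. So $Z:=D(E)$, with its corner rounded, satisfies (i).

\emph{Step 3: the metric.} For all large $R$, Proposition \ref{prop:cap} applies to $W_R$ with $W'=\{s<6\}$, $W''=\{s>5\}$ and $\Lambda=\Lambda(m,d,q)$. This follows from Step 1, Proposition \ref{prop:uniform} and Lemma \ref{lem:disc}. The threshold for $R$ depends on $A$, but $\Lambda$ does not. Fix $\eps\le\eps_0$ with $8n\eps^2\le1$. By Proposition \ref{prop:cap}, Lemma \ref{lem:disc} and Lemma \ref{lem:glue}, we obtain smooth metrics $h_R$ on $\de Z$ with
\[
\Ric_{h_R}\ge(n-1-o(1))R^{-2}\,.
\]
For a suitable $\delta_R\to0$, the metrics $(1-\delta_R)R^{-2}h_R$ have $\Ric\ge n-1$.

\emph{Step 4: the limit.} On $\{s>6\}$ we have $h_R=ds^2+\lambda_R^2g_R+\eps^2\phi_R^2g_{S^q}$. So the rescaled metrics converge smoothly to that of $J^{d,q}_\eps$ on the complement of the sphere $\{s=0\}$ in $J^{d,q}_\eps$. In particular the sequence is noncollapsed. As in the proof of Theorem \ref{thm:open}, the set $\{s\le6\}$ is covered by $C(R/r)^d$ balls of $h_R$-radius $r$, for $1\le r\le R$. The rest of any limit therefore has finite $\haus^d$-measure. By Section \ref{sub:small}, the limit is $J^{d,q}_\eps$.
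\end{proof}

\subsection{Proof of Theorem \ref{thm:closed}}

Put $d=2m+2$ and $q=n-2m-3\ge m$. Apply Proposition \ref{prop:compact} with $K=M$ and $\xi=TM\oplus\R^{q+1-m}$. We claim that $\de Z$ is diffeomorphic to $M\times S^{n-m}$.

Since $\dim Z>2m$, the homotopy equivalence $M\to Z$ is homotopic to an embedding into the interior. Its normal bundle is stably trivial and has rank $n+1-m>m$, so it is trivial. The complement of an open tubular neighbourhood is a cobordism from $M\times S^{n-m}$ to $\de Z$. The cobordism is simply connected by general position, and so are its two ends. By excision it has no homology relative to $M\times S^{n-m}$. The claim follows from the $h$-cobordism theorem \cite{Milnor}.

The volumes converge to $\eps^q\vol(S^n)$. For given $n$ there are finitely many values of $m$, and this gives $v(n)$.\qed

\subsection{Proof of Theorem \ref{thm:skeleton}}

Apply Proposition \ref{prop:compact} with $q=2$, $d=n-3$ and $\xi$ trivial, and let $X:=\de Z$. By duality, $H_k(Z,X)\cong H^{n+1-k}(K)=0$ for $k\le n-m$. Both spaces are simply connected, so $X\to Z\simeq K$ is $(n-m)$-connected. Taking the least $\eps$ over the finitely many admissible values of $m$, we get a constant depending only on $n$.\qed

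\subsection{Proof of the corollaries}

Corollary \ref{cor:class} follows directly from Theorem \ref{thm:open}.

\begin{proof}[Proof of Corollary \ref{cor:finite}]
For (i), apply Theorem \ref{thm:skeleton} with $m=3$ to a Moore space whose second homology is the given group. Then $X$ has the homology of $K$ in degrees below $n-3$, and Poincar\'e duality shows that it is a rational homology sphere.

For (ii), there are infinitely many smooth manifolds homotopy equivalent to $\mathbb{CP}^3$ whose first Pontryagin classes have pairwise different divisibilities \cite{Wall}. Their products with $S^{n-6}$ are pairwise non-homeomorphic, by the topological invariance of rational Pontryagin classes \cite{Novikov}. Apply Theorem \ref{thm:closed} with $m=6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cones}]
B\"ohm \cite{Bohm} constructed a complete Ricci-flat metric on $S^n\times\R^3$ of the form
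\[
dr^2+a(r)^2g_{S^n}+b(r)^2g_{S^2}\,,
\]
where $a(r)/r$ and $b(r)/r$ tend to positive constants. Replace $(S^n,g_{S^n})$ by $M\times S^{n-m}$ with a metric satisfying $\Ric\ge n-1$ and $\vol\ge v(n)$. This adds a nonnegative term to the Ricci tensor. The blow-down of the resulting manifold is a cone over $M\times S^{n-m}\times S^2$, whose density is bounded below in terms of $n$. It is a noncollapsed Ricci limit space, and it is its own tangent cone at the vertex.
\end{proof}

\end{document}
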